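\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}

\begin{document}
\title[A supercritical parabolic problem]{Unbounded global solutions to a supercritical heat equation in domains with thin holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the nonnegative solutions of
\[
u_t-\Delta u=u^p\quad\text{in }\Omega\times(0,\infty),\qquad u=0\quad\text{on }\partial\Omega\times(0,\infty),
\]
where $\Omega\subset\R^N$ is bounded and smooth and $p>\frac{N+2}{N-2}$. If $\Omega$ is convex, every global solution is known to be bounded. We show that this is false for general domains. If $N\geq11$ and $p$ exceeds the Joseph--Lundgren exponent, then any domain can be perforated, arbitrarily close to a given point, so that the problem has global classical solutions which grow exponentially. In symmetric domains we also obtain solutions which blow up in infinite time along a sphere.

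The proof passes to the space of orbits, where thin spherical holes become punctures. The punctures are used to create a singular steady state with zero boundary values, and a finite dimensional argument gives solutions which converge to it.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the large time behavior of the solutions to
\begin{equation}\label{heat}
u_t-\Delta u=u^p\ \text{ in }\Omega\times(0,T),\qquad u=0\ \text{ on }\partial\Omega\times(0,T),\qquad u(\cdot,0)=u_0,
\end{equation}
where $\Omega$ is a bounded smooth domain in $\R^N$, $N\geq3$, the function $u_0\in C(\overline\Omega)$ is nonnegative and vanishes on $\partial\Omega$, and $p>p_S(N):=\frac{N+2}{N-2}$. Solutions are always classical, and those which exist for all $t>0$ are called global.

Must a global solution be bounded? This question goes back to Ni, Sacks and Tavantzis \cite{nst}. For $p<p_S(N)$ the answer is yes in every domain \cite{cl,g,q}. For $p=p_S(N)$ it is no \cite{gv,gk,cdm}. In the supercritical case boundedness was first proved for radial solutions in a ball \cite{gv,m,cfg}. It holds for all solutions if $\Omega$ is convex, by the work of Chou, Du and Zheng \cite{cdz} and Blatt and Struwe \cite{bs}; see also \cite{s}. To our knowledge the question has remained open for nonconvex domains. We refer to \cite[Section 22]{qs} for a survey.

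The known supercritical examples of unbounded global solutions concern other problems. Pol\'a\v cik and Yanagida \cite{py} found them for the Cauchy problem in $\R^N$. Dold, Galaktionov, Lacey and V\'azquez \cite{dglv} studied them in a ball with positive boundary data. Both works rely on the explicit singular steady state, which vanishes nowhere. For problem \eqref{heat} in some nonconvex domains, del Pino, Musso and Wei \cite{dmw} constructed solutions which blow up along a circle, but they do so in finite time.

We shall show that the answer is negative. To obtain blow-up along a sphere we pass to the orbit space, as Clapp, Faya and Pistoia \cite{cfp} do for the stationary problem. They drill a thin hole around an orbit of a symmetry group and use the projection onto the orbit space, in their case a Hopf map, to get a weighted problem in a punctured domain of lower dimension. The puncture compensates for an obstruction, and a finite dimensional reduction yields a solution which concentrates along a sphere. Here we use many punctures, and we adjust their sizes so that the Dirichlet problem acquires a steady state which is singular along an orbit.

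We fix some notation. Let $\Gamma$ be a closed subgroup of $O(N)$, possibly trivial, and let $\Theta$ be a $\Gamma$-invariant bounded smooth domain in $\R^N$. Let $z_0\in\Theta$ be a point whose orbit $S:=\Gamma z_0$ is principal, i.e. the isotropy group of $z_0$ acts trivially on the normal space to $S$ at $z_0$. We identify this normal space with $\R^n$, so that $n=N-\dim S$, and we set
\[
r(z):=\operatorname{dist}(z,S),\qquad S_\lambda:=\{z\in\R^N:r(z)<\lambda\},\qquad B_\lambda:=\{x\in\R^n:|x|<\lambda\}.
\]
For small $\lambda_*$ we have $\overline{S_{\lambda_*}}\subset\Theta$, and each $z\in S_{\lambda_*}$ lies on the orbit of exactly one point $z_0+x$ with $x\in B_{\lambda_*}$. The map $\pi(z):=x$ is a submersion and $|\pi|=r$. It satisfies
\begin{equation}\label{red}
\Delta(u\circ\pi)=(\Delta_*u)\circ\pi,\qquad \Delta_*u:=\frac1a\operatorname{div}(a\,\mathsf M\nabla u).
\end{equation}
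Here $a\,dx$ is the image of Lebesgue measure under $\pi$, and $\mathsf M^{ij}\circ\pi=\nabla\pi^i\cdot\nabla\pi^j$. The weight $a$ is smooth and positive, and the matrix $\mathsf M$ is smooth and positive definite, with $\mathsf M(0)=I$. We identify invariant functions on $S_{\lambda_*}$ with functions on $B_{\lambda_*}$. A \emph{tube} is a set $\pi^{-1}(K)$, where $K\subset B_{\lambda_*}\smallsetminus\{0\}$ is diffeomorphic to a closed $n$-ball. Thus it is a closed tubular neighborhood of an orbit.

Finally, let
\[
\alpha:=\frac2{p-1},\qquad\beta:=\alpha(n-2-\alpha),\qquad U:=\beta^{\frac1{p-1}}r^{-\alpha},
\]
and recall that the Joseph--Lundgren exponent \cite{jl} is
\[
p_{JL}(n):=1+\frac4{n-4-2\sqrt{n-1}}\ \text{ if }n\geq11,\qquad p_{JL}(n):=\infty\ \text{ if }n\leq10.
\]
Our results are the following.

\begin{theorem}\label{steady}
Let $n\geq3$, $p>p_S(n)$ and $\varrho>0$. There are a bounded smooth domain $\Omega$, obtained by deleting from $\Theta$ finitely many disjoint tubes contained in $S_\varrho$, and a $\Gamma$-invariant function $u_*\in C^2(\overline\Omega\smallsetminus S)\cap H^1_0(\Omega)$, such that
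\[
-\Delta u_*=u_*^p\ \text{ and }\ u_*>0\ \text{ in }\Omega\smallsetminus S,\qquad u_*=0\ \text{ on }\partial\Omega,
\]
and $u_*=U(1+O(r^\sigma))$ as $r\to0$, for some $\sigma\in(0,1)$.
\end{theorem}

\begin{theorem}\label{main}
Let $n\geq11$ and $p>p_{JL}(n)$, and let $\Omega$ and $u_*$ be as in Theorem \ref{steady}. There is an unbounded set of numbers $\omega>0$ for each of which problem \eqref{heat} has a $\Gamma$-invariant global solution $u$, positive for $t>0$, with
\[
C^{-1}e^{\omega t}\leq\|u(\cdot,t)\|_\infty\leq Ce^{\omega t}\qquad\text{for all }t\geq0
\]
and some $C>0$. As $t\to\infty$, $u(\cdot,t)\to u_*$ uniformly on compact subsets of $\overline\Omega\smallsetminus S$, and $u(\cdot,t)\to\infty$ uniformly on $S$.
\end{theorem}

We single out two cases. If $\Gamma$ is trivial, then $S$ is a point and tubes are diffeomorphic to closed balls. This gives the answer to the question above.

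\begin{theorem}
Let $N\geq11$ and $p>p_{JL}(N)$. Let $\Theta$ be any bounded smooth domain in $\R^N$, for instance a ball, and let $z_0\in\Theta$. By deleting finitely many holes from an arbitrarily small neighborhood of $z_0$, one obtains a smooth domain in which problem \eqref{heat} has unbounded global solutions.
\end{theorem}

Next, let $\Gamma=O(k+1)$ act on the first $k+1$ coordinates of $\R^N$. Alternatively, let $\Gamma$ be the group of unit complex numbers ($k=1$) or unit quaternions ($k=3$), acting on $\R^N=\mathbb C^m$ or $\R^N=\mathbb H^m$ by multiplication, so that the orbits are Hopf fibers. In each case every orbit other than a fixed point is a principal orbit and a round $k$-sphere.

\begin{theorem}
Let $\Gamma$ be one of these groups, $1\leq k\leq N-11$ and $p>p_{JL}(N-k)$. Let $S\subset\Theta$ be an orbit which is a $k$-sphere. By deleting from $\Theta$ finitely many thin spherical holes, arbitrarily close to $S$, one obtains a smooth domain in which problem \eqref{heat} has global solutions that blow up, as $t\to\infty$, exactly along $S$.
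\end{theorem}

Besides the symmetry reduction of \cite{cfp}, we use several known ideas. That many small holes act like an absorption term is classical \cite{cm}. The weighted linear theory at an isolated singularity is that of \cite{chs,mp}; see \cite{dd} for a related perturbation of a singular solution. The mechanism of exponential growth is the one found in \cite{dglv}. Unstable modes are removed by a topological argument as in \cite{hv}, and the bounded supersolutions come from the concave truncation of \cite{bcmr}.

Theorem \ref{steady} is proved in section 2. In section 3 we describe the eigenfunctions of the linearized problem near $S$. In section 4 we reduce the construction of the solution to a finite dimensional problem and prove Theorem \ref{main}. The last section discusses the exponents $p\leq p_{JL}(N)$, for which we do not settle the question.

\section{The singular steady state}

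In this section $n\geq3$ and $p>p_S(n)$, so $\alpha<\frac{n-2}2$. The letters $c,C$ denote positive constants, $\Delta_x$ is the Laplacian of $\R^n$, and $r=|x|$ in $\R^n$.

Fix $q>N$. For functions on an open subset $O$ of $\R^n\smallsetminus\{0\}$ or of $\Theta\smallsetminus S$, and $s\in\R$, we set
\begin{align*}
\|f\|_{(s)}&:=\sup_{\lambda>0}\lambda^{s-\frac nq}\|f\|_{L^q(O\cap\{\lambda/2<r<\lambda\})},\\
\|\phi\|_{(2,s)}&:=\|\phi\|_{(s)}+\|\nabla\phi\|_{(s+1)}+\|D^2\phi\|_{(s+2)}.
\end{align*}
For invariant functions near $S$, the norms computed in $\R^N$ and in $\R^n$ are equivalent. For functions on $\R^n\smallsetminus\{0\}$, and for invariant functions on $\Theta\smallsetminus S$, Sobolev's inequality gives
\begin{equation}\label{sob}
|\phi|+r|\nabla\phi|\leq C\|\phi\|_{(2,s)}\,r^{-s}.
\end{equation}

The function $U$ solves $\Delta_xU+U^p=0$ in $\R^n\smallsetminus\{0\}$, and the linearized operator is $L_0:=\Delta_x+p\beta r^{-2}$. If $Y_\ell$ is a spherical harmonic of degree $\ell$, then $L_0(r^{-\zeta}Y_\ell)=0$ if and only if $\zeta$ is one of the two roots $\zeta_\ell^\pm$ of
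\[
\zeta(n-2-\zeta)=p\beta-\ell(\ell+n-2).
\]
We call the numbers $\operatorname{Re}\zeta_\ell^\pm$ \emph{exceptional}. Every bounded interval contains finitely many of them.

\begin{lemma}\label{model}
If $s$ is not exceptional, there is a linear operator $G_0$ such that $L_0G_0f=f$ and $\|G_0f\|_{(2,s)}\leq C\|f\|_{(s+2)}$ for every $f$ on $\R^n\smallsetminus\{0\}$ with $\|f\|_{(s+2)}<\infty$.
\end{lemma}

\begin{proof}
Write $\phi=r^{-s}\Phi(t,\cdot)$ and $f=r^{-s-2}F(t,\cdot)$, where $t=\log r$ and the second variable is in $\mathbb S^{n-1}$. On the harmonics of degree $\ell$ the equation $L_0\phi=f$ reads
\[
(\partial_t-s+\zeta_\ell^+)(\partial_t-s+\zeta_\ell^-)\Phi_\ell=F_\ell .
\]
There is $c>0$ with $|s-\operatorname{Re}\zeta_\ell^\pm|\geq2c$ for all $\ell$. So each factor is inverted by convolution with a kernel bounded by $e^{-2c|t|}$, and the product by a kernel bounded by $Ce^{-c|t|}$, uniformly in $\ell$. Minkowski's inequality gives
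\[
\|\Phi(t)\|_{L^2(\mathbb S^{n-1})}\leq C\int_\R e^{-c|t-t'|}\|F(t')\|_{L^2(\mathbb S^{n-1})}\,dt'\leq C\|f\|_{(s+2)}.
\]
The interior $W^{2,q}$-estimates on $\R\times\mathbb S^{n-1}$ complete the proof.
\end{proof}

We fix $\sigma\in(0,\min\{1,\alpha\})$ such that $s_0:=\alpha-\sigma>0$ is not exceptional.

\begin{lemma}\label{local}
For some $\rho_0\in(0,\lambda_*)$ there is a smooth positive solution $U_0$ of $\Delta_*U_0+U_0^p=0$ in $B_{\rho_0}\smallsetminus\{0\}$ with $\|U_0-U\|_{(2,s_0)}\leq1$. For every small $\rho$, the operator $\Delta_*+pU_0^{p-1}$ on $B_\rho\smallsetminus\{0\}$ has a right inverse $G_1$ with $\|G_1f\|_{(2,s_0)}\leq C\|f\|_{(s_0+2)}$.
\end{lemma}

\begin{proof}
We look for $U_0=U+\phi$, where
\[
\phi=-G_0\Big[1_{B_{\rho_0}}\Big((\Delta_*-\Delta_x)(U+\phi)+(U+\phi)^p-U^p-pU^{p-1}\phi\Big)\Big].
\]
Since $\mathsf M(0)=I$, we have $|(\Delta_*-\Delta_x)\phi|\leq C(r|D^2\phi|+|\nabla\phi|)$. If $\|\phi\|_{(2,s_0)}\leq1$, then $|\phi|\leq Cr^\sigma U$ by \eqref{sob}. So on this unit ball the right-hand side has norm at most $C(\rho_0^{1-\sigma}+\rho_0^\sigma)$ and Lipschitz constant at most $C\rho_0^\sigma$. It is a contraction for small $\rho_0$. The same estimates show that $(\Delta_*+pU_0^{p-1})G_0(1_{B_\rho}\,\cdot\,)$ differs from the identity on $B_\rho$ by an operator of norm at most $C\rho^\sigma$. A Neumann series gives $G_1$.
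\end{proof}

We fix such a $\rho$, with $6\rho<\min\{\rho_0,\varrho\}$, and set $\mathcal A:=\{z\in\R^N:2\rho<r<3\rho\}$. The next lemma extends $U_0$ to a subsolution with zero boundary values.

\begin{lemma}\label{sub}
There is a $\Gamma$-invariant function $\bar u\in C^2(\overline\Theta\smallsetminus S)$, positive in $\Theta\smallsetminus S$ and equal to $U_0$ in $S_\rho$, such that $\bar u=0$ and $\partial_\nu\bar u<0$ on $\partial\Theta$. The function
\[
g:=\Delta\bar u+\bar u^p
\]
is smooth, nonnegative and supported in $\{\rho\leq r\leq4\rho\}$, and $g\geq1$ in $\mathcal A$.
\end{lemma}

\begin{proof}
Let $\vartheta$ solve $-\Delta\vartheta=1$ in $\Theta\smallsetminus\overline{S_\rho}$ with zero boundary values. For small $\eta>0$ the function $\eta(1+\vartheta)$ is a supersolution of $-\Delta v=v^p$. Monotone iteration starting from $0$ gives an invariant positive solution $v$ in $\Theta\smallsetminus\overline{S_\rho}$, with $v=\eta$ on $\partial S_\rho$ and $v=0$ on $\partial\Theta$. By Hopf's lemma, $\partial_\nu v<0$ on $\partial\Theta$.

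Let $b:=\exp\big(-\frac1{(r-\rho)(4\rho-r)}\big)$ for $\rho<r<4\rho$, and $b:=0$ elsewhere. Then $\Delta b=b''+b'\Delta r$, and $b''/|b'|\to+\infty$ at both ends of $(\rho,4\rho)$. So there is $\delta\in(0,\min_{\overline{\mathcal A}}b)$ such that $\Delta b\geq0$ where $b\leq\delta$. Let $\chi$ be a smooth function of $r$ with $0\leq\chi\leq1$, equal to $1$ for $r\leq2\rho$ and to $0$ for $r\geq3\rho$. Set
\[
\bar u:=\chi U_0+(1-\chi)v+Kb .
\]
Where $b\leq\delta$, the function $\bar u$ is locally $U_0+Kb$ or $v+Kb$. Hence $g\geq K\Delta b\geq0$ there, and $g=0$ where $b=0$. Where $b\geq\delta$, we have $g\geq(K\delta)^p-CK-C\geq1$ if $K$ is large.
\end{proof}

Let $X$ be the Banach space of invariant functions $\phi$ on $\Theta\smallsetminus S$ with $\|\phi\|_{(2,s_0)}<\infty$ and $\phi=0$ on $\partial\Theta$. Let $Y$ be the space of invariant functions $f$ with $\|f\|_{(s_0+2)}<\infty$. The operator
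\[
\mathcal L:=\Delta+p\bar u^{p-1}:X\to Y
\]
is bounded. It need not be onto, but its cokernel can be controlled from $\mathcal A$.

\begin{proposition}\label{linear}
There is a finite dimensional space $\mathcal E$ of invariant functions in $C_c^\infty(\mathcal A)$ such that the map $X\times\mathcal E\to Y$, $(\phi,e)\mapsto\mathcal L\phi-e$, has a bounded right inverse $\mathcal G$.
\end{proposition}

\begin{proof}
Let $\chi_1\in C_c^\infty(S_\rho)$ be invariant and equal to $1$ in $S_{\rho/2}$. For $f\in Y$, the function $f_1:=f-\mathcal L(\chi_1G_1f)$ vanishes in $S_{\rho/2}$, and $\|f_1\|_{L^q(\Theta)}\leq C\|f\|_Y$. Let $\Delta^{-1}$ be the inverse of the Dirichlet Laplacian in $\Theta$. Since $s_0>0$, the operator $Pf:=\chi_1G_1f+\Delta^{-1}f_1$ is bounded from $Y$ to $X$. Moreover,
\[
\mathcal LPf=f+p\bar u^{p-1}\Delta^{-1}f_1 .
\]
The last term is a compact operator on $Y$. Indeed, $\Delta^{-1}:L^q(\Theta)\to C(\overline\Theta)$ is compact, and multiplication by $\bar u^{p-1}\leq Cr^{-2}$ maps continuous invariant functions boundedly into $Y$. So $\mathcal LP$ is a Fredholm operator. In particular, every subspace of $Y$ which contains $\mathcal LX$ is closed and has finite codimension.

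Let $\ell\in Y^*$ vanish on $\mathcal LX$ and on the invariant functions in $C_c^\infty(\mathcal A)$. On the elements of $Y$ which vanish near $S$, it is given by integration against an invariant function $\xi\in L^{q'}_{loc}(\overline\Theta\smallsetminus S)$. Averaging test functions over $\Gamma$, we see that $\xi=0$ in $\mathcal A$ and that $\Delta\xi+p\bar u^{p-1}\xi=0$ in $\Theta\smallsetminus S$. This set is connected, so $\xi=0$ by unique continuation. Then $\ell(f)=\ell(f_1)=0$ for all $f\in Y$.

It follows that $Y=\mathcal LX+\mathcal E$ for some $\mathcal E$ as in the statement. The operator $P$ provides a bounded right inverse on the range of $\mathcal LP$, and we extend it to a finite dimensional complement.
\end{proof}

We now replace the source $g$ by point masses in the orbit space. Each of them will open a hole. Let $G$ be the Dirichlet Green function of $-\Delta_*$ in $B_{6\rho}$ with respect to the measure $a\,dx$. Since the coefficients are smooth, it satisfies the standard estimates
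\begin{equation}\label{green1}
|\nabla_x^i\nabla_y^jG(x,y)|\leq C|x-y|^{2-n-i-j},\qquad i,j\in\{0,1\},\quad x,y\in B_{5\rho}.
\end{equation}
If, in addition, $|x-y|$ is small, then
\begin{equation}\label{green2}
G(x,y)\geq c|x-y|^{2-n},\qquad(x-y)\cdot\nabla_xG(x,y)\leq-c|x-y|^{2-n}.
\end{equation}
Tile $\R^n$ by cubes $Q_i$ with small side $h$ and centers $x_i$. Fix $\chi_2\in C_c^\infty(B_{5\rho}\smallsetminus\overline{B_{\rho/2}})$ equal to $1$ near the shell $\{\rho\leq r\leq4\rho\}$. For a bounded function $f$ supported in this shell we set
\[
m_i(f):=\int_{Q_i}fa\,dx,\qquad W_h[f]:=\chi_2\Big(\int G(\cdot,y)f(y)a(y)\,dy-\sum_im_i(f)G(\cdot,x_i)\Big).
\]
We regard $W_h[f]$ as an invariant function on $\Theta$. Note that $|m_i(f)|\leq Ch^n\|f\|_\infty$.

\begin{lemma}\label{sinks}
Away from the points $x_i$ with $m_i(f)\neq0$ we have $\Delta_*W_h[f]=-f+k_h[f]$, where $k_h[f]$ is supported in $\operatorname{supp}\nabla\chi_2$. In each cube $Q_i$,
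\[
W_h[f]=-m_i(f)G(\cdot,x_i)+E_h[f].
\]
Moreover, $|k_h[f]|+|E_h[f]|+|\nabla E_h[f]|\leq Ch|\log h|\,\|f\|_\infty$.
\end{lemma}

\begin{proof}
Let $\|f\|_\infty=1$ and $x\in Q_i\cap B_{5\rho}$. If $Q_j$ does not touch $Q_i$ and $y\in Q_j$, then \eqref{green1} bounds $G(x,y)-G(x,x_j)$ by $Ch|x-y|^{1-n}$, and its $x$-gradient by $Ch|x-y|^{-n}$. So these cubes together contribute $O(h)$ to $E_h[f]$ and $O(h|\log h|)$ to its gradient. The integrals over the remaining $3^n$ cubes contribute $O(h^2)$ and $O(h)$, respectively. So do the terms $m_j(f)G(x,x_j)$ for the cubes $Q_j\neq Q_i$ which touch $Q_i$. Finally, $k_h[f]$ is the commutator term produced by $\chi_2$. It is of first order and is supported in cubes with $m_i(f)=0$, so it obeys the same bound.
\end{proof}

\begin{proposition}\label{fixed}
For small $h$ there are $(\phi,e)\in X\times\mathcal E$, tending to $0$ as $h\to0$, such that
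\[
u:=\bar u+\phi+W_h[g+e]
\]
solves $\Delta u+(u^+)^p=0$ in $\Theta\smallsetminus S$, away from the orbits $\pi^{-1}(x_i)$ with $m_i(g+e)\neq0$.
\end{proposition}

\begin{proof}
By \eqref{red} and Lemma \ref{sinks}, the equation is $\mathcal L\phi-e=-R_h(\phi,e)$, where
\[
R_h(\phi,e):=k_h[g+e]+(u^+)^p-\bar u^p-p\bar u^{p-1}\phi .
\]
We show that $-\mathcal GR_h$ is a contraction on the ball $\|\phi\|_X+\|e\|_\infty\leq\eta$, for a small $\eta\leq\frac12$. Since $g\geq1$ in $\mathcal A$, on this ball we have
\begin{equation}\label{mass}
m_i:=m_i(g+e)\geq0,\qquad|m_i(e')|\leq2\|e'\|_\infty\,m_i\quad\text{for all }e'\in\mathcal E .
\end{equation}
The difference of two values of $R_h$ is the integral, along a segment with direction $(\phi',e')$, of
\[
R_h':=k_h[e']+p\big((u^+)^{p-1}-\bar u^{p-1}\big)\phi'+p(u^+)^{p-1}W_h[e'] .
\]
We estimate this expression in three regions.

In $S_{\rho/2}$ we have $W_h=k_h=0$ and $|\phi|\leq C\eta\bar u$. Hence $|R_h'|\leq C\eta r^{-2}|\phi'|$ there.

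Next, let $Z_h$ be the preimage under $\pi$ of the balls of radius $h^{\frac{n-1}{n-2}}$ centered at those $x_i$ whose cube meets the shell. Its measure is $O(h^{\frac n{n-2}})$. Outside $Z_h$, \eqref{green1} and Lemma \ref{sinks} give $|W_h[f]|\leq Ch|\log h|\,\|f\|_\infty$. So, outside $Z_h\cup S_{\rho/2}$,
\[
|R_h'|\leq C(\eta+h|\log h|)^{\kappa}\big(\|\phi'\|_X+\|e'\|_\infty\big),\qquad\kappa:=\min\{1,p-1\}.
\]

Finally, in $Z_h$ we have $u=\bar u+\phi+E_h[g+e]-m_iG(\cdot,x_i)$. Thus $u^+\leq C$, and $m_iG(\cdot,x_i)\leq C$ wherever $u>0$. By \eqref{mass}, $|W_h[e']|\leq C\|e'\|_\infty$ wherever $u>0$. Hence $|R_h'|\leq C(\|\phi'\|_X+\|e'\|_\infty)$ in $Z_h$.

Outside $S_{\rho/2}$ the norm of $Y$ is equivalent to that of $L^q$. So the Lipschitz constant of $R_h$ on the ball is at most $C\eta^\kappa+o(1)$ as $h\to0$. In the same way, $R_h(0,0)$ vanishes in $S_{\rho/2}$, is bounded in $Z_h$, and tends uniformly to $0$ elsewhere. Therefore $\|R_h(0,0)\|_Y\to0$. We fix $\eta$ small, take $h$ small, and apply the contraction principle.
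\end{proof}

\noindent\textbf{Proof of Theorem \ref{steady}.}\quad
Let $u$ be given by Proposition \ref{fixed}, with $h$ small. By \eqref{sob}, Lemma \ref{sub} and Lemma \ref{sinks}, $u$ is positive in $\Theta\smallsetminus S$ outside the cubes with $m_i>0$, and $\partial_\nu u<0$ on $\partial\Theta$. In a cube with $m_i>0$ we have $u=w-m_iG(\cdot,x_i)$, where $w\geq c_0>0$ and $|\nabla w|\leq C$, uniformly in $i$ and $h$.

Let $\rho_i:=Km_i^{1/(n-2)}$, with $K$ large and independent of $i$ and $h$. Then $\rho_i\leq Ch^{n/(n-2)}<h/4$. By \eqref{green1}, $u>0$ at the points of $Q_i$ with $|x-x_i|\geq\rho_i$. For $0<|x-x_i|\leq\rho_i$, \eqref{green2} gives
\[
(x-x_i)\cdot\nabla u\geq cK^{2-n}-C\rho_i>0 .
\]
So, along each ray from $x_i$, the function $u$ increases from $-\infty$ and crosses zero once, transversally. Hence $K_i:=\{x\in Q_i:u\leq0\}$, which includes $x_i$, is a closed starshaped set bounded by a radial graph.

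Elliptic regularity shows that $u$ is of class $C^{2,\theta}$ near $\partial K_i$ and up to $\partial\Theta$, for some $\theta>0$. In fact $\partial K_i$ is of class $C^\infty$. To see this, write the level sets $\{u=s\}$ locally as graphs $x_n=H(x',s)$, after a rotation. Then $H\in C^{2,\theta}$ solves a quasilinear elliptic equation which depends smoothly on all of its arguments, except for the factor $(s^+)^p$. Difference quotients in $x'$ and Schauder estimates show, by induction, that all $x'$-derivatives of $H$ are in $C^{2,\theta}$. So $H(\cdot,0)$ is smooth.

Set $\Omega:=\Theta\smallsetminus\bigcup_i\pi^{-1}(K_i)$ and $u_*:=u|_\Omega$. The deleted sets are disjoint tubes in $S_\varrho$ around orbits of codimension $n\geq3$, so $\Omega$ is connected. Near $S$ we have $u_*=U_0+\phi$. By \eqref{sob}, $u_*=U(1+O(r^\sigma))$ and $|\nabla u_*|\leq Cr^{-\alpha-1}$. Since $\alpha<\frac{n-2}2$, it follows that $u_*\in H^1_0(\Omega)$.\hfill$\square$

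\section{The asymptotic expansion of the eigenfunctions}

From now until the end of section 4 we assume $p>p_{JL}(n)$. For $p>p_S(n)$ this is equivalent to $p\beta<\frac{(n-2)^2}4$. Let $\gamma$ be the smaller root of $\gamma(n-2-\gamma)=p\beta$. Since $\alpha(n-2-\alpha)=\beta<p\beta$, we have
\[
\alpha<\gamma<\tfrac{n-2}2 .
\]
All the roots $\zeta_\ell^\pm$ are now real. The smaller ones satisfy $\gamma=\zeta_0^->\zeta_1^->\cdots$, and the larger ones are at least $n-2-\gamma$.

We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and the norm of $L^2(\Omega)$, and $H_0^1(\Omega)^\Gamma$ for the space of invariant functions in $H^1_0(\Omega)$. Set
\[
V:=pu_*^{p-1},\qquad\mathcal H:=-\Delta-V,\qquad\mathfrak q(w):=\int_\Omega\big(|\nabla w|^2-Vw^2\big).
\]
Near $S$ we have $V=p\beta r^{-2}(1+O(r^\sigma))$. So \eqref{red} gives, for each fixed $s$,
\begin{equation}\label{power}
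\mathcal H\,r^{-s}=\big(s(n-2-s)-p\beta+O(r^\sigma)\big)r^{-s-2}\qquad\text{as }r\to0 .
\end{equation}
By Hardy's inequality in $\R^n$, for $w\in H^1_0(\Omega)^\Gamma$ supported close to $S$,
\begin{equation}\label{hardy1}
\mathfrak q(w)\geq c\big(\|\nabla w\|^2+\|w/r\|^2\big).
\end{equation}
A partition of unity then gives
\begin{equation}\label{hardy2}
\mathfrak q(w)+C\|w\|^2\geq c\big(\|\nabla w\|^2+\|w/r\|^2\big)\qquad\text{for all }w\in H^1_0(\Omega)^\Gamma .
\end{equation}
Therefore the invariant functions in $L^2(\Omega)$ have an orthonormal basis $(\varphi_j)$ of eigenfunctions of $\mathcal H$. They belong to $H^1_0(\Omega)^\Gamma\cap C^1(\overline\Omega\smallsetminus S)$, and we may take $\varphi_1>0$. By comparison with the Dirichlet Laplacian, the eigenvalues $\mu_1\leq\mu_2\leq\cdots$ satisfy $\mu_j\geq cj^{2/N}-C$.

\begin{proposition}\label{eigen}
There are constants $C$, $M$ and $\kappa_j$ such that
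\[
|\varphi_j|\leq C(1+|\mu_j|)^Mr^{-\gamma}\ \text{ in }\Omega\smallsetminus S,\qquad\varphi_j=(\kappa_j+o(1))\,r^{-\gamma}\ \text{ as }r\to0 .
\]
Moreover, $\kappa_j\neq0$ for infinitely many $j$.
\end{proposition}

\begin{proof}
Fix $\tau\in(0,\sigma)$ with $\gamma-\tau>\zeta_1^-$. Let $h_\pm:=r^{-\gamma}\mp r^{\tau-\gamma}$ and $r_j:=c_1(1+|\mu_j|)^{-1}$. By \eqref{power}, for some $c_\tau>0$,
\[
(\mathcal H-\mu_j)h_\pm=\pm c_\tau r^{\tau-\gamma-2}\big(1+O(r^{\sigma-\tau})+O(|\mu_j|r^{2-\tau})\big).
\]
So, if $c_1$ is small, $h_+$ is a supersolution and $h_-$ is a subsolution of $\mathcal H-\mu_j$ in $S_{r_j}$. Both are comparable to $r^{-\gamma}$ and belong to $H^1(S_{r_j})$. The inequalities hold weakly across $S$, which has zero capacity. By \eqref{hardy1}, the weak maximum principle holds for $\mathcal H-\mu_j$ on invariant functions in $S_{r_j}$.

Outside $S_{r_j/2}$ we have $|V+\mu_j|\leq Cr_j^{-2}$. Local estimates on balls of radius comparable to $r_j$ give $|\varphi_j|\leq Cr_j^{-N/2}$ outside $S_{r_j}$. Comparison with a multiple of $h_+$ proves the first assertion. Comparison with a multiple of $h_-$ shows that $\varphi_1\geq cr^{-\gamma}$ near $S$.

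Now fix $j$ and work in $B:=B_{r_j/2}\smallsetminus\{0\}$. Interior estimates give $\|\varphi_j\|_{(2,\gamma)}<\infty$ in $B$. Hence
\[
f:=L_0\varphi_j=(\Delta_x-\Delta_*)\varphi_j-(V-p\beta r^{-2}+\mu_j)\varphi_j
\]
satisfies $\|f\|_{(\gamma-\tau+2)}<\infty$ in $B$. The number $\gamma-\tau$ is not exceptional, so Lemma \ref{model} provides $\tilde\varphi=O(r^{\tau-\gamma})$ with $L_0\tilde\varphi=f$ in $B$. The difference $\varphi_j-\tilde\varphi$ is annihilated by $L_0$ and is $O(r^{-\gamma})$. Its expansion in spherical harmonics therefore contains only the powers $r^{-\zeta_\ell^-}$. Thus it equals $\kappa_jr^{-\gamma}+O(r^{-\zeta_1^-})$, first in $L^2(\mathbb S^{n-1})$ and then, by interior estimates, uniformly. This proves the second assertion, and $\kappa_1>0$.

Suppose that $\kappa_j=0$ for all $j>J$, and let $f\in C_c^\infty(\Omega\smallsetminus S)$ be invariant. Since $V$ is smooth in $\Omega\smallsetminus S$, we have $\mu_j^m\langle f,\varphi_j\rangle=\langle\mathcal H^mf,\varphi_j\rangle$ for every $m$. So the coefficients $\langle f,\varphi_j\rangle$ decay faster than any power of $\mu_j$. By the first assertion, $\sum_j\langle f,\varphi_j\rangle r^\gamma\varphi_j$ converges uniformly to $r^\gamma f$. Letting $r\to0$, we obtain
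\[
\Big\langle f,\sum_{j\leq J}\kappa_j\varphi_j\Big\rangle=0 .
\]
As $f$ is arbitrary, $\kappa_1=0$. This is a contradiction.
\end{proof}

\section{The finite dimensional reduction}

Choose any $j$ with $\mu_j>0$ and $\kappa_j\neq0$. Write $\mu:=\mu_j$ and $\varphi:=\kappa_j^{-1}\varphi_j$. Fix $\theta\in(0,1)$ such that
\[
\theta\leq p-1,\qquad\gamma':=\gamma+\theta(\gamma-\alpha)<\tfrac{n-2}2 ,
\]
and fix $\nu\in(\mu,(1+\theta)\mu)$ which is not an eigenvalue. Let $E$ be the finite dimensional space spanned by the eigenfunctions with eigenvalue less than $\nu$, and let $\Pi$ be the $L^2$-orthogonal projection onto $E$. By Proposition \ref{eigen} and \eqref{power}, there is $r_0>0$ such that $\overline{S_{r_0}}\subset\Omega$ and, for $0<r\leq r_0$,
\begin{equation}\label{r0}
\tfrac12\leq r^\gamma\varphi\leq2,\qquad\tfrac12U\leq u_*\leq2U,\qquad\big(\mathcal H-(1+\theta)\mu\big)r^{-\gamma'}\geq cr^{-\gamma'-2}.
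\end{equation}
For small $\eps>0$ we set
\[
\eps_t:=\eps e^{-\mu t},\qquad\lambda_t:=\eps_t^{\frac1{\gamma-\alpha}},\qquad R(t):=\eps^{1+\frac\theta2}e^{-\nu t}.
\]
Then
\begin{equation}\label{scales}
\eps_t^{1+\theta}\leq\eps^{\theta/2}R(t),\qquad R(t)\leq\eps^{\theta/2}\eps_t .
\end{equation}

For $d$ in the ball $D:=\{d\in E:\|d\|\leq2R(0)\}$, let $u$ be the solution of \eqref{heat} with initial value
\[
u_0:=(u_*-w_d)^+,\qquad w_d:=\eps\varphi+d .
\]
In what follows, constants do not depend on $\eps$, $d$ or $t$. We have $|d|\leq CR(0)r^{-\gamma}$. Near $\partial\Omega$ we have $|w_d|\leq C\eps\operatorname{dist}(\cdot,\partial\Omega)\leq u_*$, by Hopf's lemma. Hence, for small $\eps$,
\begin{equation}\label{data}
\tfrac12\eps\varphi\leq w_d\leq2\eps\varphi\ \text{ in }S_{r_0},\qquad w_d>u_*\ \text{ in }S_{c\lambda_0},\qquad w_d\leq u_*\ \text{ in }\Omega\smallsetminus S_{C\lambda_0}.
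\end{equation}
In particular, $u_0$ vanishes near $S$ and on $\partial\Omega$. It is Lipschitz continuous and nontrivial, and it depends continuously on $d$ in $C(\overline\Omega)$. The solution $u$ is $\Gamma$-invariant by uniqueness, and it is positive for $t>0$.

Set
\[
w:=u_*-u,\qquad\psi:=w-\eps_t\varphi,\qquad F:=u^p-u_*^p+Vw\geq0 .
\]
Since $u_*$ is a weak solution in $H_0^1(\Omega)$, we have
\begin{equation}\label{eqpsi}
\partial_tw+\mathcal Hw=-F,\qquad\partial_t\psi+\mathcal H\psi=-F\qquad\text{in }H^{-1}(\Omega).
\end{equation}
Moreover, $\psi(0)=d-(w_d-u_*)^+$, so \eqref{data} gives
\begin{equation}\label{init}
\|\psi(0)-d\|\leq C\eps\lambda_0^{\frac n2-\gamma}\leq C\eps^{1+\theta}=C\eps^{\theta/2}R(0).
\end{equation}

The next result says that the finite dimensional part $\Pi\psi$ controls the whole solution. Its proof uses the comparison principle in punctured neighborhoods of $S$. Each time, the required inequality is evident close to $S$, because $u$ is bounded on $[0,T]$. So the principle is only applied in regions where the coefficients are bounded.

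\begin{proposition}\label{apriori}
Let $\eps$ be small enough and $d\in D$. Assume that $u$ exists on $[0,T]$, where $T\geq0$, and that $\|\Pi\psi(t)\|\leq R(t)$ on $[0,T]$. Then, for $t\in[0,T]$,
\begin{enumerate}
\item[(a)] $|\psi|\leq C\eps^{\theta/2}\eps_t$ in $\Omega\smallsetminus S_{r_0}$,
\item[(b)] $0\leq w\leq2\eps_t\varphi$ in $S_{r_0}\smallsetminus S$,
\item[(c)] $\|rF\|\leq C\eps_t^{1+\theta}$,
\item[(d)] $c\lambda_t^{-\alpha}\leq\|u(\cdot,t)\|_\infty\leq C\lambda_t^{-\alpha}$.
\end{enumerate}
The constants do not depend on $T$.
\end{proposition}

\begin{proof}
Consider the inequality
\begin{equation}\label{boot}
|\psi|\leq\eps^{\theta/4}\eps_t\qquad\text{in }\Omega\smallsetminus S_{r_0}.
\end{equation}
It holds with room to spare at $t=0$, when $\psi=d$ in this set. We assume that it holds on $[0,T']$, with $T'\leq T$, and deduce (a), (b) and (c) on that interval. Since (a) improves \eqref{boot}, continuity in $t$ then gives these assertions on $[0,T]$.

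By \eqref{boot},
\begin{equation}\label{lateral}
\tfrac12\eps_t\varphi\leq w\leq2\eps_t\varphi\qquad\text{on }\partial S_{r_0}.
\end{equation}
Comparing $u$ with $u_*$, and using \eqref{data}, we get $w\geq0$ in $S_{r_0}\smallsetminus S$. The function $\underline u:=u_*-2\eps_t\varphi$ tends to $-\infty$ at $S$. By convexity,
\[
\partial_t\underline u-\Delta\underline u=u_*^p-2\eps_tV\varphi\leq(\underline u^+)^p .
\]
So $u\geq\underline u$ in $S_{r_0}\smallsetminus S$, and (b) follows.

In $S_{r_0}\smallsetminus S$ we have $0\leq w\leq u_*$, and hence $F\leq Cu_*^{p-1-\theta}w^{1+\theta}$. Outside $S_{r_0}$ both $u$ and $u_*$ are bounded, so $F\leq C|w|^{1+\theta}$. By (b) and \eqref{boot},
\begin{equation}\label{F}
0\leq F\leq C\eps_t^{1+\theta}r^{-\gamma'-2}\qquad\text{in }\Omega\smallsetminus S .
\end{equation}
Since $2\gamma'+2<n$, this proves (c).

Let $\psi^\perp:=\psi-\Pi\psi$. All eigenvalues of $\mathcal H$ on $E^\perp$ exceed $\nu$. Combining this with \eqref{hardy2}, we find $\nu'>\nu$ such that
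\[
\mathfrak q(\psi^\perp)\geq\nu'\|\psi^\perp\|^2+c\|\psi^\perp/r\|^2 .
\]
We test \eqref{eqpsi} with $\psi^\perp$ and use $|\langle F,\psi^\perp\rangle|\leq\|rF\|\,\|\psi^\perp/r\|$. By (c) and \eqref{scales},
\[
\frac d{dt}\|\psi^\perp\|^2+2\nu'\|\psi^\perp\|^2\leq C\eps^\theta R(t)^2 .
\]
Together with \eqref{init}, this gives $\|\psi^\perp(t)\|\leq C\eps^{\theta/2}R(t)$. Hence $\|\psi(t)\|\leq2R(t)$. In $\Omega\smallsetminus S_{r_0/2}$ the potential $V$ is bounded, $|F|\leq CR(t)$ and $|\psi(0)|\leq CR(0)$. Also, $\psi=0$ on $\partial\Omega$. The local $L^2$--$L^\infty$ estimate for \eqref{eqpsi} on the time interval $[(t-1)^+,t]$ gives $|\psi(t)|\leq CR(t)$ in $\Omega\smallsetminus S_{r_0}$. By \eqref{scales}, this proves (a).

We turn to (d). If $K$ is large, then $2\eps_t\varphi\leq\frac12u_*$ where $r=K\lambda_t$. So the lower bound follows from (b). For the upper bound, set
\[
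\underline w:=\tfrac12\eps_t\varphi-K\eps_t^{1+\theta}r^{-\gamma'}=\eps_t\Big(\tfrac12\varphi-K\big(\lambda_t/r\big)^{\gamma'-\gamma}r^{-\gamma}\Big).
\]
For large $K$, \eqref{r0} and \eqref{F} show that $\partial_t\underline w+\mathcal H\underline w\leq-F$ in $S_{r_0}\smallsetminus S$. We have $\underline w\leq w$ on $\partial S_{r_0}$ by \eqref{lateral}, and near $S$ because $\underline w<0$ there. At $t=0$ we have $w=\min\{u_*,w_d\}$. Here $\underline w\leq w$ by \eqref{data}, since $\underline w\leq0$ in $S_{C\lambda_0}$ if $K$ is large. Therefore $w\geq\underline w$ in $S_{r_0}\smallsetminus S$.

It follows that there are constants $K'$ and $c_1\in(0,1)$ such that
\[
u\leq(1-c_1)u_*\qquad\text{where }r=K'\lambda_t .
\]
By \eqref{data}, after decreasing $c_1$, the same inequality holds at $t=0$ in $S_{K'\lambda_0}$. Recall also that $u_0=0$ in $S_{c\lambda_0}$. Fix $t_1\in[0,T]$ and consider the region
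\[
\mathcal D:=\{(z,t):r(z)<K'\lambda_t,\ 0\leq t\leq t_1\}.
\]
At each point of its parabolic boundary, either $u=0$, or $u\leq(1-c_1)u_*$ and $r\geq c\lambda_{t_1}$.

For $\delta>0$, the function $\Phi_\delta(s):=s(1+\delta s^{p-1})^{-1/(p-1)}$ is concave and bounded by $\delta^{-1/(p-1)}$. It satisfies $\Phi_\delta'(s)s^p=\Phi_\delta(s)^p$. Hence
\[
-\Delta\Phi_\delta(u_*)\geq\Phi_\delta(u_*)^p\qquad\text{in }S_{r_0}\smallsetminus S .
\]
Take $\delta:=c_2\lambda_{t_1}^2$ with $c_2$ small. Since $u_*^{p-1}\leq Cr^{-2}$, we have $\Phi_\delta(u_*)\geq(1-c_1)u_*$ where $r\geq c\lambda_{t_1}$. So $u\leq\Phi_\delta(u_*)$ on the parabolic boundary of $\mathcal D$. For $\eta\in(0,1)$, the function $(1-\eta)\Phi_\delta(u_*)+\eta u_*$ is a supersolution by convexity, it is at least $\Phi_\delta(u_*)$, and it tends to $+\infty$ at $S$. Comparing $u$ with it and letting $\eta\to0$, we get
\[
u\leq\delta^{-1/(p-1)}=C\lambda_{t_1}^{-\alpha}\qquad\text{in }\mathcal D .
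\]
Outside $S_{K'\lambda_{t_1}}$, the same bound holds at time $t_1$ by (a) and (b). This proves (d).
\end{proof}

\noindent\textbf{Proof of Theorem \ref{main}.}\quad
Fix a small $\eps$. For $d\in D$, let $T(d)$ be the supremum of those $T$ such that $u$ exists on $[0,T]$ and $\|\Pi\psi\|<R$ on $[0,T]$. We set $T(d):=0$ if $\|\Pi\psi(0)\|\geq R(0)$. We claim that $T(d)=\infty$ for some $d$.

Assume that $T(d)<\infty$ for all $d\in D$. By (d), the solution stays bounded on $[0,T(d))$, so it exists beyond $T(d)$. Moreover, $\|\Pi\psi\|\geq R$ at time $T(d)$, with equality if $T(d)>0$. Let $\mu'<\nu$ be the largest eigenvalue of $\mathcal H$ on $E$. If equality holds at time $T(d)$, then \eqref{eqpsi}, (c) and \eqref{scales} give, at that time,
\[
\frac12\frac d{dt}\big(\|\Pi\psi\|^2-R^2\big)=\nu R^2-\mathfrak q(\Pi\psi)-\langle F,\Pi\psi\rangle\geq\big(\nu-\mu'-C\eps^{\theta/2}\big)R^2>0 .
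\]
Thus $\|\Pi\psi\|>R$ immediately after $T(d)$. Since $u$ depends continuously on $d$, so does $T(d)$. Therefore
\[
\Psi:D\to E\smallsetminus\{0\},\qquad\Psi(d):=\Pi\psi(T(d)),
\]
is continuous. If $\|d\|=2R(0)$, then \eqref{init} shows that $T(d)=0$ and $\langle\Psi(d),d\rangle>0$. By Brouwer's theorem, $\Psi$ must have a zero. This contradiction proves the claim.

For $d$ with $T(d)=\infty$, the solution is global and Proposition \ref{apriori} holds for all $t\geq0$. By (d), its norm is comparable to $e^{\omega t}$ with
\[
\omega=\frac{\alpha\mu_j}{\gamma-\alpha}.
\]
These numbers form an unbounded set, by Proposition \ref{eigen}. By (a) and (b), $u(\cdot,t)\to u_*$ uniformly on compact subsets of $\overline\Omega\smallsetminus S$. In particular, for each small $\lambda$ we have $u\geq c\lambda^{-\alpha}$ on $\partial S_\lambda$ for all large $t$. Since $u$ is a nonnegative supersolution of the heat equation, $\liminf_{t\to\infty}\min_Su(\cdot,t)\geq c\lambda^{-\alpha}$. Letting $\lambda\to0$ completes the proof.\hfill$\square$

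\section{Final remarks}

Theorem \ref{main} does not cover the exponents $p_S(N)<p\leq p_{JL}(N)$. In particular, we do not know whether unbounded global solutions exist for supercritical $p$ when $N\leq10$. The steady state of Theorem \ref{steady} is available for all of these exponents. However, the solutions we have constructed lie below it near $S$, and this is impossible if $p<p_{JL}(n)$.

\begin{proposition}
Let $p_S(n)<p<p_{JL}(n)$, let $\Omega$ and $u_*$ be as in Theorem \ref{steady}, and let $\overline{S_\lambda}\subset\Omega$. No global solution of \eqref{heat} satisfies $u\leq u_*$ in $S_\lambda\smallsetminus S$ for all large $t$ and converges to $u_*$ locally uniformly in $S_\lambda\smallsetminus S$.
\end{proposition}

\begin{proof}
In this range $p\beta>\frac{(n-2)^2}4$. The constant in Hardy's inequality is optimal, so by scaling we find a smooth domain $O$, with closure in $S_\lambda\smallsetminus S$, on which the first Dirichlet eigenvalue of $-\Delta-pu_*^{p-1}$ is negative. Call it $-2\delta$, and let $\xi>0$ be a corresponding eigenfunction.

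Suppose that such a solution exists. For large $t$, the function $w:=u_*-u$ is positive in $S_\lambda\smallsetminus S$ by the strong maximum principle. It satisfies $\partial_tw-\Delta w\geq(pu_*^{p-1}-\delta)w$ in $O$, because $u\to u_*$ uniformly there. Multiplying by $\xi$ and integrating, we get
\[
\frac d{dt}\int_Ow\xi\geq\delta\int_Ow\xi>0 .
\]
This contradicts $w\to0$.
\end{proof}

\end{document}
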